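\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arsinh}{arsinh}

\numberwithin{equation}{section}

\title[The sharp exponent in the gradient estimate]{The Sharp Exponent in the Bombieri--De Giorgi--Miranda Gradient Estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}


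\begin{document}

\begin{abstract}
We determine the optimal exponent in the interior gradient estimate for the minimal surface equation in three, four and five variables, and its asymptotic value in high dimensions. Let $\gamma_n$ be the infimum of the numbers $\gamma$ for which all nonnegative solutions on a ball $B_R\subset\R^n$ satisfy
\[
        |\nabla u(0)|\leq C(n,\gamma)\exp\bigl(\gamma\,u(0)/R\bigr).
\]
Finn found $\gamma_2=\pi/2$ in 1963. We show that
\[
        \gamma_3=j_{0,1},\qquad \gamma_4=\pi,\qquad \gamma_5=j_{1,1},
        \qquad \lim_{n\to\infty}\frac{\gamma_n}{n}=\frac12,
\]
where $j_{\alpha,1}$ is the first positive zero of the Bessel function $J_\alpha$.

A steep graph is close to a vertical cylinder, and the growth of its slope is governed by the first Jacobi eigenvalue of the cross-section. This eigenvalue can be arbitrarily large for a general cross-section. We prove that for $n\le5$ it is largest for the flat disk among cross-sections through the center of the ball. Along a weighted geodesic, this statement becomes a scalar derivative inequality, which has an explicit positivity certificate.
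\end{abstract}

\maketitle

\section{Introduction and main results}

A basic question about minimal graphs is how steep such a graph can be above the center of a ball, given its height there. Let $u\geq0$ solve
\begin{equation}\label{eq:mse}
        \dv\frac{\nabla u}{W}=0,
        \qquad
        W=\sqrt{1+|\nabla u|^2},
\end{equation}
in $B_R\subset\R^n$. The interior gradient estimate states that
\begin{equation}\label{eq:bdm}
        W(0)\leq C\exp\left(\gamma\,\frac{u(0)}{R}\right),
\end{equation}
with $C$ and $\gamma$ independent of $u$ and $R$. We write $\gamma_n$ for the infimum of the exponents $\gamma$ for which \eqref{eq:bdm} holds with some $C=C(n,\gamma)$.

In two variables, Finn \cite{Finn} obtained \eqref{eq:bdm} and showed that $\gamma_2=\pi/2$; see also Serrin \cite{Serrin}. Bombieri, De Giorgi and Miranda \cite{BDM} proved \eqref{eq:bdm} in every dimension, and Trudinger \cite{Trudinger} gave a shorter proof. Finn's examples show that the exponential form is necessary in every dimension. The higher-dimensional proofs do not identify the exponent, however. To our knowledge, $\gamma_n$ has not been determined for any $n\geq3$, nor has its asymptotic behavior.

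We solve this problem for $n=3,4,5$, and asymptotically as $n\to\infty$. Throughout the paper,
\[
        m=n-1,\qquad j=j_{(n-3)/2,\,1}.
\]
Thus $j^2$ is the first Dirichlet eigenvalue of the unit ball of $\R^m$. For $n=2$ this gives Finn's value $j=\pi/2$.

\begin{theorem}[Sharp gradient estimate]\label{thm:main}
Let $n\in\{3,4,5\}$ and $\gamma>j$. Every nonnegative solution of \eqref{eq:mse} in $B_R\subset\R^n$ satisfies
\[
        W(0)\leq C(n,\gamma)\exp\left(\gamma\,\frac{u(0)}{R}\right).
\]
No such estimate holds with $\gamma<j$. Hence
\[
        \gamma_3=j_{0,1}=2.4048\ldots,\qquad
        \gamma_4=\pi,\qquad
        \gamma_5=j_{1,1}=3.8317\ldots.
\]
\end{theorem}

\begin{theorem}[The exponent in all dimensions]\label{thm:all}
For every $n\geq3$,
\[
        j\leq\gamma_n\leq\frac12\left(\sqrt{n-1}+\sqrt{\log(4n)}\right)^2.
\]
In particular, $\gamma_n/n\to1/2$.
\end{theorem}

We do not find the exact value of $\gamma_n$ for $n\geq6$, and we do not decide whether the infimum defining $\gamma_n$ is attained.

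The outline of the proof resembles the solution of the Nitsche--Hopf conjecture by Kalaj and Zhu \cite{KZ}, where the obstacle is also an unbounded slope factor $W$. They pass from arbitrary graphs over the disk to a limiting family of Scherk-type graphs. Within that family they exploit the condition that the marked point lies above the center. They turn this condition into a scalar derivative inequality, and prove it with a barrier and positivity certificates. Their tools, the Weierstrass representation and the harmonic measure of arcs, are two-dimensional.

Our limiting family consists of vertical cylinders $S\times\R$, where $S$ is a minimal hypersurface in the unit ball $B\subset\R^n$. After normalization, $1/W$ converges to a positive Jacobi field on such a cylinder. Limits of this kind appear in Simon's work on entire solutions \cite{SimonEntire}. The field can decay in the vertical direction at an exponential rate of at most $\sqrt{\lambda_1(S)}$, where
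\[
        \lambda_1(S)=\inf_{0\neq\phi\in C_c^\infty(\reg S)}
        \frac{\int_S\bigl(|\nabla\phi|^2-|A|^2\phi^2\bigr)}{\int_S\phi^2}.
\]
Here $A$ is the second fundamental form and $\reg S$ is the regular part of $S$.

The difficulty is to bound $\lambda_1(S)$ from above. A flat section at distance $h$ from the center has $\lambda_1=j^2/(1-h^2)$, so the condition $0\in S$ must be used. The curvature term must be used as well, because without it the comparison with the flat disk goes in the opposite direction, by a theorem of Cheng, Li and Yau \cite{CLY}. The next theorem is the main ingredient of the paper.

\begin{theorem}[Eigenvalue comparison for central sections]\label{thm:eigen}
Let $2\leq m\leq4$, and let $S$ be a smooth minimal hypersurface, properly embedded in the unit ball of $\R^{m+1}$, with $0\in S$. Then
\[
        \lambda_1(S)\leq j^2 .
\]
Equality holds for a flat disk.
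\end{theorem}

The proof uses geodesics of a metric weighted by a positive eigenfunction. This device goes back to Schoen and Yau \cite{SY} and Fischer-Colbrie \cite{FC}, and was developed in higher dimensions by Shen and Ye \cite{ShenYe}. For $m=3$, Theorem~\ref{thm:eigen} can also be derived from a diameter estimate of Shen--Ye type, and for $m=2$ from the radial test functions of Pogorelov \cite{Pogorelov}. Our weight contains in addition a function of the Euclidean distance to the center. With this factor one argument gives the sharp constant for $m=2,3,4$.

We now state the scalar form of the problem. Let $\varphi$ be the radial first eigenfunction of the unit ball of $\R^m$:
\[
        \varphi''+\frac{m-1}{r}\varphi'+j^2\varphi=0,
        \qquad \varphi(0)=1,\qquad \varphi(1)=0.
\]
It is positive and decreasing on $[0,1)$. For $0<r<1$ put
\[
        \beta=-\frac{\varphi'}{\varphi},\qquad
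        b=\frac{m-3}{r}-\beta,\qquad
        Y=\frac{2(m-2)}{r}-2\beta .
\]
Then $\beta>0$, $\beta=O(r)$ as $r\to0$, and $\beta\to\infty$ as $r\to1$. Define
\[
        F(r,p,c,q)=-\frac{(Y-p)^2}{m-1}-p(Y-p)-(p-cb)^2-j^2+qb'+(m-q)\frac br .
\]

\begin{theorem}[Scalar derivative inequality]\label{thm:scalar}
Let $2\leq m\leq4$. For $0<r<1$, $p\in\R$ and $c^2\leq q\leq1$,
\[
        c\,Y'(r)\geq F(r,p,c,q).
\]
\end{theorem}

Geometrically, $Y$ is a barrier for a Riccati inequality along the weighted geodesic. The condition $0\in S$ allows the geodesic to start on the correct side of this barrier.

Section~\ref{sec:lower} constructs the comparison graphs which show that $\gamma_n\geq j$. Section~\ref{sec:limits} reduces the upper bound to an eigenvalue estimate. Section~\ref{sec:center} reduces that estimate to Theorem~\ref{thm:scalar}, which is proved in Section~\ref{sec:scalar}. Section~\ref{sec:completion} assembles the proofs. Appendix~\ref{app:second} derives the second variation formula, and Appendix~\ref{app:all} contains the eigenvalue bound needed in high dimensions. By scaling we take $R=1$, and we assume $n\geq3$.

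\section{The comparison graphs and the lower bound}\label{sec:lower}

Write $x=(y,x_n)\in\R^m\times\R$. Fix $0<\lambda<j$ and $M>0$, and set
\[
        \phi(y)=\varphi(\lambda|y|/j),\qquad \phi_1=\varphi(\lambda/j).
\]
Then $\Delta\phi=-\lambda^2\phi$ and $\phi\geq\phi_1>0$ for $|y|\leq1$. Define
\[
        w(y,x_n)=\frac1\lambda\arsinh\left(\frac{\phi_1\sinh(\lambda M)}{\phi(y)}\,x_n\right).
\]
This function is odd in $x_n$, and $|w|\leq M$ on $\overline B$. Its separated form imitates Scherk's surface $\sinh x\sinh z=\cos y$.

\begin{lemma}[Comparison graphs]\label{lem:sub}
In $B\cap\{x_n>0\}$ one has
\[
        \dv\frac{\nabla w}{\sqrt{1+|\nabla w|^2}}\geq0 .
\]
\end{lemma}

\begin{proof}
The graph $z=w(y,x_n)$ is also the graph
\[
        x_n=\tau(y,z)=\phi(y)h(z),
        \qquad
        h(z)=\frac{\sinh(\lambda z)}{\phi_1\sinh(\lambda M)},
\]
and $\{z<w\}=\{x_n>\tau\}$. It therefore suffices to show that
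\[
        Q:=(1+|\nabla\tau|^2)\Delta\tau-D^2\tau(\nabla\tau,\nabla\tau)\leq0
        \qquad\text{for }z>0.
\]
With $s=|y|$,
\[
        Q=(1+\tau_z^2)\Delta_y\tau+(1+\tau_s^2)\tau_{zz}
        -2\tau_s\tau_z\tau_{sz}+\frac{m-1}{s}\tau_s^3 .
\]
Since $\Delta\phi=-\lambda^2\phi$ and $h''=\lambda^2h$, this equals
\[
        -\lambda^2\phi^3hh'^2+\phi\phi_s^2h\,(\lambda^2h^2-2h'^2)
        +\frac{m-1}{s}\phi_s^3h^3 .
\]
All three terms are nonpositive, because $h>0$, $h'\geq\lambda h$ and $\phi_s\leq0$.
\end{proof}

\begin{proposition}[Lower bound]\label{prop:lower}
There is a solution $v$ of \eqref{eq:mse} in $B$ with
\[
        |v|\leq M,\qquad v(0)=0,\qquad
        |\nabla v(0)|\geq\frac{\phi_1}{\lambda}\sinh(\lambda M).
\]
Consequently, $\gamma_n\geq j$.
\end{proposition}

\begin{proof}
The Dirichlet problem for \eqref{eq:mse} on a ball is uniquely solvable for continuous data \cite[Chapter 16]{GT}. Let $v$ be the solution equal to $w$ on $\partial B$. Then $|v|\leq M$, and $v$ is odd in $x_n$ by uniqueness. So $v=w$ on the whole boundary of the half-ball $B\cap\{x_n>0\}$. Lemma~\ref{lem:sub} and the comparison principle give $v\geq w$ in the half-ball. Hence
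\[
        \partial_nv(0)\geq\partial_nw(0)=\frac{\phi_1}{\lambda}\sinh(\lambda M).
\]
Apply \eqref{eq:bdm} to $M+v$, let $M\to\infty$, and then let $\lambda\to j$.
\end{proof}

\section{Vertical limits and the spectral reduction}\label{sec:limits}

\subsection{Facts about minimizing boundaries}

Let $u$ solve \eqref{eq:mse} in $B$. Let $\Sigma\subset B\times\R$ be its graph and $E=\{z<u(x)\}$ its subgraph. The function $\nu=1/W$ satisfies
\[
        \Delta_\Sigma\nu+|A|^2\nu=0,
\]
and $E$ locally minimizes perimeter in $B\times\R$. We write $\mathbf B_s(\xi)$ for balls in $\R^{n+1}$, and $\omega_k$ for the volume of the unit ball of $\R^k$. The following results will be used.

\begin{enumerate}
\item[(F1)] \emph{Density} \cite{Giusti,SimonGMT}. If $\xi\in\Sigma$ and $\mathbf B_s(\xi)\subset B\times\R$, then
\[
        \HH^n(\Sigma\cap\mathbf B_s(\xi))\geq\omega_ns^n,
        \qquad
        |\mathbf B_s(\xi)\setminus E|\geq c(n)s^{n+1}.
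\]
\item[(F2)] \emph{Compactness and regularity} \cite{Giusti,SimonGMT}. A sequence of such graphs has a subsequence converging to a minimizing boundary $\Sigma_\infty$, as varifolds and locally in Hausdorff distance. The singular set of $\Sigma_\infty$ has dimension at most $n-7$, and is empty for $n\leq6$. Near regular points the convergence is smooth, with multiplicity one.
\item[(F3)] \emph{Connectedness} \cite{BG,Ilmanen}. The components of $\Sigma_\infty$ form a locally finite family, and the regular part of each component is connected.
\item[(F4)] \emph{Weak Harnack inequality} \cite[Theorem 6]{BG}. There are $\theta\in(0,1)$ and $C$, depending only on $n$, with the following property. If $\xi\in\Sigma$, $\mathbf B_s(\xi)\subset B\times\R$, and $\psi>0$ is superharmonic on $\Sigma$, then
\[
        \int_{\Sigma\cap\mathbf B_{\theta s}(\xi)}\psi\leq Cs^n\inf_{\Sigma\cap\mathbf B_{\theta s}(\xi)}\psi .
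\]
\end{enumerate}

We also need an area bound. Test \eqref{eq:mse} with $\max\{-L,\min\{u,L\}\}$ on $B_s$ and let $s\to1$. This gives $\int_{\{|u|<L\}}|\nabla u|^2/W\leq Ln\omega_n$. Since $W=|\nabla u|^2/W+1/W$,
\begin{equation}\label{eq:area}
        \HH^n(\Sigma\cap\{|z|<L\})\leq Ln\omega_n+\omega_n .
\end{equation}

We call a relatively closed set $S\subset B$ an \emph{admissible section} if:
\begin{itemize}
\item $0\in S$, and $S$ is the support of a stationary $m$-varifold of multiplicity one;
\item $\reg S$ is connected, and the singular set has dimension at most $n-8$ (it is empty for $n\leq7$);
\item $\HH^m(S)\leq n\omega_n/2$.
\end{itemize}

\begin{proposition}[Spectral reduction]\label{prop:reduction}
Let $\Lambda>0$, and suppose that $\lambda_1(S)\leq\Lambda^2$ for every admissible section $S$. Then $\gamma_n\leq\Lambda$.
\end{proposition}

The rest of this section proves this proposition. We assume its hypothesis and fix $\lambda>\Lambda$.

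\subsection{The slope along the axis}

Put $\rho=\theta/6$ and
\[
        Q_z=B_\rho\times(z-\rho,z+\rho),
        \qquad
        a(z)=\inf_{\Sigma\cap Q_z}\nu,
\]
with $\inf\emptyset=\infty$. If $\xi\in\Sigma\cap Q_z$, then $Q_z\subset\mathbf B_{\theta/2}(\xi)$. Hence (F4), with $s=1/2$, gives
\begin{equation}\label{eq:volume}
        \bigl|\{x\in B_\rho:|u(x)-z|<\rho\}\bigr|=\int_{\Sigma\cap Q_z}\nu\leq Ca(z).
\end{equation}

Suppose that $z,z'$ lie in the interval $u(B_{\rho/2})$ and $|z-z'|\leq\rho$. Then $u(x)=(z+z')/2$ for some $x\in B_{\rho/2}$, and the ball $\mathbf B_{\rho/2}(x,u(x))$ lies in $Q_z\cap Q_{z'}$. By (F1) and \eqref{eq:volume}, $a(z')\leq Ca(z)$. Iterating, we find $C_0=C_0(n)\geq1$ such that
\begin{equation}\label{eq:chain}
        a(z')\leq C_0^{1+|z-z'|}a(z)
        \qquad\text{for all }z,z'\in u(B_{\rho/2}).
\end{equation}
The next lemma replaces the rate $\log C_0$ by $\lambda$ where the graph is steep.

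\begin{lemma}[Sharp rate]\label{lem:step}
There is $\eta=\eta(n,\lambda)\in(0,\rho/2)$ with the following property. If $u$ solves \eqref{eq:mse} in $B$, $z\in u(B_\eta)$ and $a(z)\leq\eta$, then
\[
        a(z-L)\leq e^{\lambda L}a(z)
        \qquad\text{for some }L\in[1,1/\eta].
\]
\end{lemma}

\begin{proof}
Suppose not. After vertical translations, we obtain solutions $u_k$ and points $x_k\to0$ with $u_k(x_k)=0$, $0<a_k(0)\leq1/k$ and
\begin{equation}\label{eq:contra}
        a_k(-L)>e^{\lambda L}a_k(0)\qquad\text{for }1\leq L\leq k.
\end{equation}
By (F2), a subsequence of the graphs $\Sigma_k$ converges to some $\Sigma_\infty\ni0$. Let $\Sigma'$ be the component of $\Sigma_\infty$ through $0$.

The functions $\psi_k=\nu_k/a_k(0)$ are positive Jacobi fields. They are at least $1$ on $\Sigma_k\cap Q_0$, and their integrals over this set are bounded by \eqref{eq:volume}. By (F3), $\reg\Sigma'$ is connected, and it meets $Q_0$. The classical Harnack and Schauder estimates therefore give a subsequence converging, locally smoothly on $\reg\Sigma'$, to a positive Jacobi field $\psi$.

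In particular $\nu_k=a_k(0)\psi_k\to0$ on $\reg\Sigma'$, so the vertical vector $e_{n+1}$ is tangent to $\reg\Sigma'$. By (F3), $\Sigma'$ is stationary. The first variation along $\zeta e_{n+1}$ gives $\int_{\Sigma'}\partial_z\zeta=0$ for every test function $\zeta$. Hence $\Sigma'=S\times\R$. The set $S$ is an admissible section: the area bound follows from \eqref{eq:area} as $L\to\infty$, and the other properties from (F2) and (F3). Moreover, \eqref{eq:contra} gives
\begin{equation}\label{eq:growth}
        \psi(\cdot,-L)\geq e^{\lambda L}
        \qquad\text{on }B_\rho\cap\reg S,\quad L\geq1.
\end{equation}

Fix $\sigma\in(\Lambda,\lambda)$. Choose a smooth connected domain $D\Subset\reg S$ which meets $B_\rho$ and on which $-\Delta_S-|A|^2$ has first Dirichlet eigenvalue $\mu\leq\sigma^2$. Let $\phi>0$ be the eigenfunction, and put
\[
        G(z)=\int_D\phi\,\psi(\cdot,z)>0.
\]
Since $\psi_{zz}+\Delta_S\psi+|A|^2\psi=0$, Green's formula gives
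\[
        G''=\mu G+\int_{\partial D}\psi\,\partial_{\rm out}\phi\leq\sigma^2G .
\]
Thus $g=G'/G$ satisfies $g'\leq\sigma^2-g^2$ on all of $\R$. If $g<-\sigma$ at some point, then $g$ would tend to $-\infty$ in finite time. Hence $g\geq-\sigma$, and $G(-L)\leq e^{\sigma L}G(0)$. For large $L$ this contradicts \eqref{eq:growth}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduction}}

Let $u\geq0$ be a solution, and put
\[
        M=u(0),\qquad \kappa=\nu(0)e^{\lambda M},\qquad I=u(B_\eta)\subset[0,\infty).
\]
We must bound $\kappa$ from below by a positive constant depending only on $n$ and $\lambda$. We may assume $\kappa\leq\eta$.

Start with $z_0=M$, for which $a(z_0)\leq\nu(0)=\kappa e^{-\lambda z_0}$. Suppose that $z_i\in I$ and
\[
        a(z_i)\leq\kappa e^{-\lambda z_i}.
\]
Then $a(z_i)\leq\eta$, so Lemma~\ref{lem:step} gives $z_{i+1}\in[z_i-1/\eta,z_i-1]$ with the same bound. After finitely many steps the sequence leaves the interval $I$. Every $z\in I$ with $z\leq M+1$ is therefore within distance $1/\eta$ of some $z_i\in I$. By \eqref{eq:chain},
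\[
        a(z)\leq C(n,\lambda)\,\kappa e^{-\lambda z}
        \qquad\text{for }z\in I\cap[0,M+1].
\]
Summing \eqref{eq:volume} over a maximal $\rho$-separated subset of $I\cap[0,M+1]$, we obtain
\[
        \bigl|\{x\in B_\eta:u(x)\leq M+1\}\bigr|\leq C(n,\lambda)\,\kappa .
\]
On the other hand, (F1) for the ball $\mathbf B_\eta(0,M)$ shows that this set has measure at least $c(n)\eta^n/2$. Hence $\kappa\geq c(n,\lambda)>0$, which is \eqref{eq:bdm} with exponent $\lambda$. Since $\lambda>\Lambda$ was arbitrary, $\gamma_n\leq\Lambda$. \qed

\section{The centering condition and weighted geodesics}\label{sec:center}

In this section we deduce Theorem~\ref{thm:eigen} from Theorem~\ref{thm:scalar}. Let $S$ be as in Theorem~\ref{thm:eigen}, and suppose that $\lambda_1(S)>j^2$. Passing to the component through $0$ does not decrease $\lambda_1$, so we take $S$ connected.

All operators below are those of $S$. Put $r=|x|$ and $q=|\nabla r|^2\leq1$. Minimality gives $\Delta r^2=2m$, and hence
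\begin{equation}\label{eq:radial}
        \Delta\chi(r)=q\chi''+(m-q)\frac{\chi'}{r}
\end{equation}
for every smooth function $\chi$. For a unit tangent vector $T$, the Gauss equation gives
\begin{equation}\label{eq:gauss}
        -\Ric(T,T)=|AT|^2\leq|A|^2 .
\end{equation}

\subsection{The weight}

By Sard's theorem there is a regular value $r_0<1$ of $r$ with $r_0^2\lambda_1(S)>j^2$. Take the first Dirichlet eigenfunction of a smooth connected domain which is relatively compact in $S$ and contains $S\cap\{r\leq r_0\}$. Then dilate by $1/r_0$. We arrive at the following situation. The set $K=S\cap\{r\leq1\}$ is compact, $1$ is a regular value of $r$, and near $K$ there is a smooth function $\psi>0$ with
\[
        \Delta\psi+|A|^2\psi=-\mu\psi,\qquad \mu>j^2 .
\]

\begin{lemma}\label{lem:f}
For small $\delta>0$, the function $f=\log\psi-\delta\sqrt r$ satisfies
\[
        \Delta f+|\nabla f|^2+|A|^2\leq-j^2\qquad\text{on }K\setminus\{0\}.
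\]
\end{lemma}

\begin{proof}
By \eqref{eq:radial}, $\Delta\sqrt r=(m/2-3q/4)r^{-3/2}\geq r^{-3/2}/4$. Let $N=\max_K|\nabla\log\psi|$. For $\delta\leq1/2$,
\[
\begin{aligned}
        \Delta f+|\nabla f|^2+|A|^2
        &\leq-\mu-\frac{\delta}{4}r^{-3/2}+\delta Nr^{-1/2}+\frac{\delta^2}{4r}\\
        &\leq-\mu+\delta\left(Nr^{-1/2}-\frac18r^{-3/2}\right).
\end{aligned}
\]
The expression in parentheses is bounded above on $(0,1]$, and $\mu>j^2$.
\end{proof}

Fix such a $\delta$. On $\{0<r<1\}$ define
\[
        U=f+\chi(r),
        \qquad
        \chi=\log\bigl(r^{m-3}\varphi\bigr).
\]
Note that $\chi'=b$.

\subsection{The minimizing curve}

Let $0<\eps<t<1$, with $\eps$ close to $0$ and $t$ close to $1$, so that both are regular values of $r$. Since $0\in S$, the level set $\{r=\eps\}$ is nonempty. Since $r^2$ is strictly subharmonic and $S$ is proper, $S$ also reaches $\{r=t\}$. As $S$ is connected, the compact set $\{\eps\leq r\leq t\}$ contains curves joining the two level sets.

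Among these curves choose one which minimizes $\int e^U\dd s$. It touches the two level sets only at its endpoints. It is therefore a smooth geodesic of the conformally changed metric, orthogonal to both level sets. Parametrize it by the original arclength $s\in[0,\ell]$, let $T$ be its unit tangent, and use dots for $s$-derivatives. Then $T=\nabla r/|\nabla r|$ at both endpoints. Put
\[
        c=\dot r,\qquad p=\dot U,\qquad
        H=\dv\frac{\nabla r}{|\nabla r|},
\]
where $H$ is only used at the endpoints. We have $c^2\leq q\leq1$ and $\dot f=p-cb$.

By Lemma~\ref{lem:second}, every smooth function $\zeta$ on $[0,\ell]$ satisfies
\begin{equation}\label{eq:index}
        0\leq\int_0^\ell e^U\Bigl[(m-1)\dot\zeta^2+\bigl(\Delta U-\dot p-\Ric(T,T)\bigr)\zeta^2\Bigr]\dd s
        -\Bigl[e^U\zeta^2H\Bigr]_0^\ell .
\end{equation}

\begin{lemma}[Reduction to the endpoints]\label{lem:ends}
Let $Z=Y(r)-p$ along the curve. There is a positive function $\zeta$ such that
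\[
        \Bigl[e^U\zeta^2(Z-H)\Bigr]_0^\ell\geq0 .
\]
\end{lemma}

\begin{proof}
Choose $\zeta>0$ with $(m-1)\dot\zeta=Z\zeta$. Then
\[
        \frac{\dd}{\dd s}\bigl(e^U\zeta^2Z\bigr)
        =e^U\zeta^2\left(pZ+\frac{2Z^2}{m-1}+cY'-\dot p\right).
\]
Hence \eqref{eq:index} becomes
\[
        0\leq\int_0^\ell e^U\zeta^2\left[-\frac{Z^2}{m-1}-pZ+\Delta U-\Ric(T,T)-cY'\right]\dd s
        +\Bigl[e^U\zeta^2(Z-H)\Bigr]_0^\ell .
\]
By Lemma~\ref{lem:f}, \eqref{eq:radial}, \eqref{eq:gauss} and $|\nabla f|^2\geq\dot f^2$,
\[
        \Delta U-\Ric(T,T)\leq-(p-cb)^2-j^2+qb'+(m-q)\frac br .
\]
The bracket under the integral is thus at most $F(r,p,c,q)-cY'$. This is nonpositive by Theorem~\ref{thm:scalar}.
\end{proof}

\subsection{The endpoint conditions}

From $p=\dot f+cb$ we get
\[
        Z=Y-cb-\langle\nabla\log\psi,T\rangle+\frac{\delta c}{2\sqrt r}.
\]
The error terms below depend on $S$ and $\psi$, but not on the curve.

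Near $0$, the hypersurface $S$ is a smooth disk through the origin. At $s=0$ we therefore have $c=|\nabla r|=1+O(\eps^2)$ and
\[
        H=\frac{m-1}{\eps}+O(1),
        \qquad
        Z=\frac{m-1}{\eps}+\frac{\delta}{2\sqrt\eps}+O(1).
\]
Hence $Z-H>0$ at $s=0$ when $\eps$ is small.

At $s=\ell$, the quantity $H$ stays bounded as $t\to1$, because $1$ is a regular value of $r$. Also
\[
        Z=-(2-c)\beta(t)+O(1)\leq-\beta(t)+O(1).
\]
Hence $Z-H<0$ at $s=\ell$ when $t$ is close to $1$.

These two signs contradict Lemma~\ref{lem:ends}. Thus Theorem~\ref{thm:scalar} implies $\lambda_1(S)\leq j^2$.

\section{Proof of the scalar derivative inequality}\label{sec:scalar}

We write $cY'-F$ as a sum of four nonnegative terms. The only properties of $\beta$ that we need are $\beta>0$ and the Riccati equation
\begin{equation}\label{eq:riccati}
        \beta'=j^2+\beta^2-\frac{m-1}{r}\beta .
\end{equation}

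\subsection{Expansion around the flat disk}

A radius of the flat disk, with $f=\log\varphi$, corresponds to $c=q=1$ and
\[
        p=p_0:=\frac{m-3}{r}-2\beta .
\]
Since $Y-p_0=(m-1)/r$ and $p_0-b=-\beta$, equation \eqref{eq:riccati} gives
\[
        F(r,p_0,1,1)
        =-\frac{2(m-2)}{r^2}+\frac{m-1}{r}\beta-\beta^2-j^2-\beta'=Y' .
\]
In general put $d=p-p_0$ and $e=1-c$. Then
\[
        Y-p=\frac{m-1}{r}-d,
        \qquad
        p-cb=-\beta+d+be .
\]
When we expand $F$, the terms which are linear in $d$ and free of $e$ cancel. We are left with
\[
        F=Y'-\frac{d^2}{m-1}-2dbe-b^2e^2+2\beta be+(1-q)\left(\frac br-b'\right).
\]
Set $P=-Y'/2-\beta b$. Completing the square in $d$, we obtain
\begin{equation}\label{eq:expand}
        cY'-F=\frac{\bigl(d+(m-1)be\bigr)^2}{m-1}
        +2Pe-(m-2)b^2e^2-(1-q)\left(\frac br-b'\right).
\end{equation}

\subsection{The positivity certificate}

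Insert the identity
\[
        2e=(1-c)^2+(1-q)+(q-c^2)
\]
into \eqref{eq:expand}. This gives
\begin{equation}\label{eq:certificate}
        cY'-F=\frac{\bigl(d+(m-1)be\bigr)^2}{m-1}
        +C_1(1-c)^2+C_2(1-q)+P\,(q-c^2),
\end{equation}
where
\[
        C_1=P-(m-2)b^2,
        \qquad
        C_2=P-\frac br+b' .
\]
By the definitions of $Y$ and $b$, and by \eqref{eq:riccati},
\[
        P=\frac{m-2}{r^2}+\beta'-\frac{m-3}{r}\beta+\beta^2
        =\frac{m-2}{r^2}+j^2+2\beta^2-\frac{2(m-2)}{r}\beta .
\]
Also,
\[
        \frac br-b'=\frac{2(m-3)}{r^2}+\beta'-\frac\beta r .
\]
Therefore
\[
        C_1=j^2+(4-m)\left(\frac{m-2}{r}-\beta\right)^2,
        \qquad
        C_2=\beta^2+(4-m)\frac{1+r\beta}{r^2}.
\]
For $2\leq m\leq4$, both $C_1$ and $C_2$ are positive, and so is $P=C_1+(m-2)b^2$. Since $c^2\leq q\leq1$, every term on the right of \eqref{eq:certificate} is nonnegative. This proves Theorem~\ref{thm:scalar}. \qed

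\begin{remark}
For $m\geq5$, the coefficient $C_2$ is negative near $r=0$. Taking $q=c^2$, with $c$ slightly less than $1$, and choosing $p$ so that the square vanishes, we see that the scalar inequality fails. This is the source of the restriction $n\leq5$ in Theorem~\ref{thm:main}.
\end{remark}

\section{Completion of the gradient estimate}\label{sec:completion}

\begin{proof}[Proof of Theorem~$\ref{thm:eigen}$]
The inequality follows from Section~\ref{sec:center} and Theorem~\ref{thm:scalar}. For a flat disk, $A=0$ and $\lambda_1=j^2$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
For $3\leq n\leq5$, an admissible section is a smooth, properly embedded minimal hypersurface through $0$, of dimension $m\in\{2,3,4\}$. Theorem~\ref{thm:eigen} and Proposition~\ref{prop:reduction} give $\gamma_n\leq j$. Proposition~\ref{prop:lower} gives $\gamma_n\geq j$. The estimate on $B_R$ follows by applying the case $R=1$ to $u(Rx)/R$.
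\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:all}$]
The lower bound is Proposition~\ref{prop:lower}. The upper bound follows from Propositions~\ref{prop:reduction} and~\ref{prop:all}. Since $j_{\alpha,1}>\alpha$ for $\alpha\geq0$, we have $j>(n-3)/2$, and the limit follows.
\end{proof}

The same exponent is optimal for bounded solutions.

\begin{corollary}\label{cor:bounded}
Let $n\in\{3,4,5\}$. Let $\mathcal W_n(M)$ be the supremum of $W(0)$ over all solutions of \eqref{eq:mse} in the unit ball with $|u|\leq M$. Then
\[
        \lim_{M\to\infty}\frac{\log\mathcal W_n(M)}{M}=j .
\]
\end{corollary}

\begin{proof}
Replacing $u$ by $-u$, we may assume $u(0)\leq0$. The upper bound is then Theorem~\ref{thm:main} applied to $M+u$. The lower bound is Proposition~\ref{prop:lower}.
\end{proof}

\appendix

\section{The second variation of weighted length}\label{app:second}

The following formula is standard. We include the computation in order to fix the signs of the boundary terms.

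\begin{lemma}\label{lem:second}
The minimizing curve of Section~$\ref{sec:center}$ satisfies \eqref{eq:index}.
\end{lemma}

\begin{proof}
The Euler--Lagrange equation of $\int e^U\dd s$ is $\dot T=\nabla^\perp U$, where $\perp$ denotes the component in $S$ normal to the curve.

Consider a variation whose endpoints stay on the two level sets. Let $X\perp T$ be its velocity and $X_2$ its acceleration. The first two derivatives of the line element are
\[
        \langle\dot X,T\rangle=-\langle\nabla U,X\rangle,
        \qquad
        |\dot X^\perp|^2-\langle R(X,T)T,X\rangle+\langle\dot X_2,T\rangle .
\]
The first two derivatives of $e^U$, divided by $e^U$, are
\[
        \langle\nabla U,X\rangle,
        \qquad
        D^2U(X,X)+\langle\nabla U,X\rangle^2+\langle\nabla U,X_2\rangle .
\]
By the Euler--Lagrange equation, the terms containing $X_2$ form a total derivative. The second variation is therefore
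\[
        \int_0^\ell e^U\Bigl[|\dot X^\perp|^2-\langle R(X,T)T,X\rangle+D^2U(X,X)-\langle\nabla U,X\rangle^2\Bigr]\dd s
        +\Bigl[e^U\langle X_2,T\rangle\Bigr]_0^\ell ,
\]
and it is nonnegative.

Take $X=\zeta E_i$, where $E_1,\ldots,E_{m-1}$ is an orthonormal frame which is parallel in the normal bundle of the curve, and sum over $i$. At each endpoint, the terms $\langle X_2,T\rangle$ add up to $-\zeta^2H$. Under the integral we use
\[
        \sum_i\Bigl(D^2U(E_i,E_i)-\langle\nabla U,E_i\rangle^2\Bigr)
        =\Delta U-D^2U(T,T)-|\nabla^\perp U|^2
        =\Delta U-\ddot U .
\]
Since $\ddot U=\dot p$, this gives \eqref{eq:index}.
\end{proof}

\section{An eigenvalue bound in all dimensions}\label{app:all}

Here the condition $0\in S$ enters through the monotonicity formula. The argument is a local version of Brooks's bound for the spectrum in terms of volume growth \cite{Brooks}.

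\begin{proposition}\label{prop:all}
Every admissible section satisfies $\lambda_1(S)\leq\Lambda^2$, where
\[
        \Lambda=\frac12\left(\sqrt m+\sqrt{\log(4n)}\right)^2 .
\]
\end{proposition}

\begin{proof}
We may assume $\lambda_1(S)=\sigma^2$ with $\sigma>0$. Let $V(s)=\HH^m(S\cap B_s)$. The monotonicity formula gives $V(s)\geq\omega_ms^m$. Since $\omega_n\leq2\omega_m$, admissibility gives $V(1)\leq n\omega_m$.

The singular set has vanishing $\HH^{m-2}$-measure, and the area ratios of $S$ are locally bounded. Hence the singular set has zero capacity. It follows by approximation that
\[
        \sigma^2\int_S\phi^2\leq\int_S|\nabla\phi|^2
\]
for every nonnegative Lipschitz function $\phi$ on $\overline B$ which vanishes on $\partial B$. For $0<s<1$ take
\[
        \phi=\sinh\bigl(\sigma(1-\max\{r,s\})\bigr).
\]
Since $|\nabla r|\leq1$ and $\cosh^2-\sinh^2=1$, we get
\[
        \sinh^2\bigl(\sigma(1-s)\bigr)V(s)\leq V(1)-V(s).
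\]
Hence
\[
        \frac14e^{2\sigma(1-s)}\leq\cosh^2\bigl(\sigma(1-s)\bigr)\leq\frac{V(1)}{V(s)}\leq ns^{-m}.
\]
Put $s=e^{-\tau}$ and use $(1-e^{-\tau})^{-1}\leq1+1/\tau$. This gives
\[
        2\sigma\leq\bigl(\log(4n)+m\tau\bigr)\left(1+\frac1\tau\right).
\]
The choice $\tau=\sqrt{\log(4n)/m}$ yields $\sigma\leq\Lambda$.
\end{proof}

\end{document}
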